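# Continuous extensions of Robertson-Walker cosmologies through the big bang

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when an expanding Robertson-Walker spacetime with $d\ge2$ space dimensions can be continued through its big bang with a continuous, nondegenerate metric. No symmetry is imposed on the extension. In the absence of particle horizons we give a necessary and sufficient condition on the scale factor $a(t)$, which only negatively curved models can satisfy. In the presence of particle horizons there is no extension if $\int_0^1a^d\,dt/t<\infty$. This covers the dust and radiation universes. A hypothesis of this kind cannot be avoided: a spatially flat cosmology with $a(t)\sim|\log t|^{-c}$ is inextendible if $c>1/(2d)$ and extendible if $c<1/(2d)$.

## 1 Introduction

The divergence of curvature at the big bang prevents the standard cosmological models from being continued with a twice differentiable metric. It does not by itself prevent a rougher continuation. This paper treats continuous metrics.

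We consider the spacetimes
$$\mathcal M=(0,\infty)\times\Sigma,\qquad g=-dt^2+a^2(t)\,h=a^2(-d\eta^2+h),\qquad d\eta=dt/a,$$
where $(\Sigma,h)$ is the simply connected space form of dimension $d\ge2$ and curvature $k\in\{-1,0,1\}$. The scale factor is smooth, positive and nondecreasing, with $a(0^+)=0$. There is a *particle horizon* if $\int_0^1dt/a<\infty$. We call $\mathcal M$ *extendible* if it embeds smoothly and isometrically as a proper open subset of a connected manifold with a continuous Lorentzian metric.

The Milne universe shows how an extension can arise. Let $k=-1$, $\eta=\int_1^t dt/a$ and $\tau=e^\eta$. Then
$$g=(ae^{-\eta})^2(-d\tau^2+\tau^2h),$$
and the second factor is the Minkowski metric inside a future light cone. If
$$k=-1\quad\text{and}\quad\lim_{t\to0^+}a(t)\exp\int_t^1\frac{dt'}{a(t')}\ \text{ exists in }(0,\infty),\tag{1}$$
the conformal factor can be continued across the cone by a constant. This is the Milne-like extension of Galloway and Ling [3], who also showed that for $d=1$ an extension always exists.

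Klein and Reschke [6] studied the spatially flat case. For the scale factors they call strongly regular, they extended the metric coefficients continuously through the big bang in Fermi coordinates. Under further hypotheses their leading coefficient is $C^1$. The extended tensor is degenerate at the big bang, where its angular part vanishes. It is natural to ask whether some other construction gives a true Lorentzian metric.

The closest earlier results are as follows. Sbierski [13, Theorems 1.5 and 1.6] proved inextendibility, in the absence of particle horizons, when $k=1$, and when $k=-1$ and the limit in Eq. (1) is infinite. Ling [9] adapted that method to flat models whose big bang is at $t=-\infty$. With particle horizons, Sbierski [12] excluded locally Lipschitz extensions. For flat models with a big bang at finite time, continuous extensions had been excluded only within certain symmetry classes [3, 5]. The survey in [5] records the general question as open.

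We prove three theorems.

1. Without a particle horizon, $\mathcal M$ is extendible if and only if Eq. (1) holds.
2. With a particle horizon, $\mathcal M$ is inextendible whenever $\int_0^1a^d\,dt/t<\infty$.
3. If $k=0$ and $a(t)\sim|\log t|^{-c}$ with $c>0$, then $\mathcal M$ is inextendible for $c>1/(2d)$ and extendible for $c<1/(2d)$.

By the first two, the degeneracy in [6] cannot be removed for any strongly regular scale factor. By the third, nondegenerate extensions of flat cosmologies do exist once strong regularity is weakened to regularity. In particular, the natural conjecture that Eq. (1) is always necessary is false.

The inextendibility proofs start from Sbierski's boundary charts [11] and compare volumes in the chart with volumes in $\mathcal M$. A different comparison of volume with proper time appears in work of Le [8]. The extension is built with the corrugation method of Nash and Kuiper [10, 7], whose Lorentzian form was studied by Boukholkhal [1]. We mollify at each step, as in [2].

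Section 2 collects the facts about boundary charts. Sections 3 and 4 treat cosmologies without and with particle horizons, and Section 5 determines the critical exponent. Examples and conclusions follow in Sections 6 and 7. The appendix, Section 8, proves the two lemmas of Section 5.

## 2 Boundary charts

Because $a$ is nondecreasing, $\mathcal M$ is future timelike geodesically complete. Every extension therefore has a past boundary point (see [4] and [13, Section 1.2]). The next lemma is the time reverse of [11, Proposition 2.2], in the form recalled in [13, Section 2].

**Lemma 1 (Sbierski).** *Suppose $\mathcal M$ is extendible and $\varepsilon>0$. The extension contains a coordinate box $U$, centered at the origin of $\mathbb R\times\mathbb R^d\ni(x^0,x)$, in which the metric coefficients are within $\varepsilon$ of the Minkowski values. There is a Lipschitz function $f$ with $f(0)=0$ whose graph is achronal in $U$ and disjoint from $\mathcal M$. The set $U^+=\{x^0>f(x)\}$ lies in $\mathcal M$, and $\partial_0$ is future directed there. Future directed causal curves in $U$ that start in $U^+$ remain in $U^+$.*

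Constants in $O(\varepsilon)$ depend only on $d$. Constants called $C$ may depend on the spacetime and the chart, and $\asymp$ denotes equality up to such constants.

Take $\varepsilon$ so small that causal vectors satisfy $|dx|\le2|dx^0|$ and nonzero vectors with $|dx|\le|dx^0|/2$ are timelike. Then $f$ is 2-Lipschitz. We call the $x^0$-lines *vertical*. In $U^+$ they are past inextendible timelike curves of $\mathcal M$, so $t\to0$ along each as it descends to the graph.

Fix $b>0$ with $\{|x^0|\le8b,\ |x|\le30b\}\subset U$, and put
$$B=\{|x|<b\},\qquad W=\{x\in\overline B,\ f(x)<x^0\le5b\},\qquad q_*=(8b,0).$$
For $k=1$ the chart will be needed only when there is a particle horizon. We then take $b$ so small that $\int_0^{t(q_*)}dt/a<\pi/4$.

For $q\in W\cup\{q_*\}$, let $P(q)$ be the set of points of $U^+\cap\{x^0>-3b\}$ from which a future directed timelike curve in $U^+$ reaches $q$. Then $W\subset P(q_*)$. A past directed causal curve of $\mathcal M$ starting at $q$ cannot meet the graph, so it stays in $U^+$ at least until $x^0$ reaches $-3b$.

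The following is a form of [12, Lemma 2.12]. The symbols $I^\pm$ and $J^\pm$ always refer to $\mathcal M$.

**Lemma 2.** *If $z\in P(q)$, then $J^+(z)\cap J^-(q)\subset U^+$. In particular, every causal curve of $\mathcal M$ with both endpoints in $W$ lies in $U^+$.*

*Proof.* Let $\gamma:[0,1]\to U^+$ be a past directed timelike curve from $q$ to $z$, and let $D_s=J^+(\gamma(s))\cap J^-(q)$. These compact sets increase with $s$, and $D_s=\bigcap_{s'>s}D_{s'}$. So the parameters $s$ with $D_s\subset U^+$ form a relatively open interval containing $0$. For such $s$, the bound on the light cones puts $D_s$ in the compact set
$$\mathcal K=\{-3b\le x^0\le8b,\ |x|\le23b,\ x^0\ge f(x)\}.$$

Let $s$ be the supremum of the interval. In conformal coordinates, $D_s$ is defined by two inequalities between $\eta$ and distance functions of $\Sigma$, which are convex on the relevant region. Hence $D_s$ is the closure in $\mathcal M$ of $I^+(\gamma(s))\cap I^-(q)$. That open set is covered by the $D_{s'}$ with $s'<s$. Therefore $D_s\subset\mathcal K\cap\mathcal M\subset U^+$, and $s=1$. The last assertion follows by taking $q=q_*$. ∎

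## 3 Cosmologies without particle horizons

In this section $\eta=\int_1^tdt/a$ tends to $-\infty$ at the big bang. Put $R=a|\eta|$ if $k=0$ and $R=ae^{-\eta}$ if $k=-1$. Asymptotically, $R$ is proportional to the area radius of a past light cone.

**Lemma 3.** *Suppose $k\le0$, there is no particle horizon, and $\mathcal M$ is extendible. Then $R$ has a limit in $(0,\infty]$ as $t\to0^+$.*

*Proof.* The idea is to measure pieces of light cones approaching the big bang, once in the chart and once in $\mathcal M$.

*Choice of cones.* For $q\in W$, let $S(q)$ be the set of $x$ with $f(x)\ge-3b$ whose vertical line meets $P(q)$. Let $A(q)$ be its Lebesgue measure. It is nondecreasing along future directed timelike curves in $W$.

It is not constant on the interior of $W$. Indeed, $S(q_1)\supset B$ for $q_1=(9b/2,0)$. Choose distinct $x_1,x_2\in B$ with $f(x_1)\le f(x_2)$, and take $q_2$ just above the graph over $x_1$. Then $S(q_2)\subset S(q_1)$, and $S(q_2)$ misses a neighborhood of $x_2$.

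So there is an interior point $q_0$ near which $A$ is not constant. Take $q^-$ and $q^+$ on the comoving line through $q_0$, just before and just after it. Write $v_\pm=\eta(q^\pm)$. The difference $\Delta=v_+-v_-$ can be made arbitrarily small. Since the timelike curves from $q^-$ to $q^+$ fill a neighborhood of $q_0$,
$$\alpha=A(q^+)-A(q^-)>0.$$

Use polar coordinates $(r,\omega)$ about this comoving line, and set $u=\eta-r$ and $v=\eta+r$. Let $N_u$ be the future light cone on which $u$ is constant, and let
$$E_u=N_u\cap P(q^+)\setminus P(q^-).$$

*Measurement in the chart.* On each vertical line, $u$ is strictly increasing and tends to $-\infty$ at the graph. So the projection $\pi(x^0,x)=x$ is injective on $N_u\cap U^+$. Moreover, the indicator function of $\pi(N_u\cap P(q^\pm))$ converges pointwise to that of $S(q^\pm)$ as $u\to-\infty$. By bounded convergence, $|\pi(E_u)|\to\alpha$.

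*Measurement in $\mathcal M$.* Follow the past directed null geodesic from $q^\pm$ in direction $\omega$ until it meets $N_u$, at the point $z^\pm$. If this segment lies in $U^+\cap\{x^0>-3b\}$, put $\xi^\pm(u,\omega)=x^0(z^\pm)+3b$. Otherwise put $\xi^\pm=0$. These functions are bounded and monotone in $u$, so
$$\beta_u=\int(\xi^+-\xi^-)\,d\omega$$
has a finite limit $\beta$ as $u\to-\infty$.

Consider a point $z$ on the generator $\omega$ of $N_u$. It belongs to $P(q^\pm)$ exactly when $v(z)<v_\pm$ and the broken null path $z\to z^\pm\to q^\pm$ lies in $U^+\cap\{x^0>-3b\}$. One implication is Lemma 2. The other holds because a broken null path can be deformed within $U^+$ to a timelike one. There are now two cases.

- If $\xi^->0$, then $z^-\in P(q^+)$, and $E_u$ meets the generator in the segment from $z^-$ to $z^+$.
- If $\xi^-=0$, then $z^-\notin P(q^+)$. Otherwise Lemma 2, applied to the path $z^-\to q^-\to q^+$, would give $\xi^->0$. So $E_u$ meets the generator in the segment from the level $x^0=-3b$ to $z^+$, or not at all if $\xi^+=0$.

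In both cases $v_-\le v\le v_+$ on the segment, and $x^0$ increases along it by $\xi^+-\xi^-$.

The degenerate metric of $N_u$ is $\varrho^2d\omega^2$, where $\varrho=aS_k(r)$, $S_0(r)=r$ and $S_{-1}(r)=\sinh r$. Use $(x^0,\omega)$ as coordinates on $E_u$. The generator with unit $x^0$-component is null and orthogonal to the $\omega$-directions. Its projection therefore has Euclidean length $1+O(\varepsilon)$ and is orthogonal to them up to $O(\varepsilon)$. Hence
$$|\pi(E_u)|=(1+O(\varepsilon))\int_{E_u}\varrho^{d-1}\,dx^0\,d\omega .$$

Both $a$ and $r$ increase along the generators. So on $E_u$ we have $\varrho_-\le\varrho\le\varrho_+$, where
$$\varrho_\pm=a\,S_k(v_\pm-\eta)\ \text{ evaluated at }\ \eta=(u+v_\pm)/2.$$
Thus
$$(1-O(\varepsilon))\,\beta_u\,\varrho_-^{d-1}\le|\pi(E_u)|\le(1+O(\varepsilon))\,\beta_u\,\varrho_+^{d-1}.$$
At these values of $\eta$, the ratio $\varrho_\pm/R$ tends to $1$ if $k=0$ and to $e^{v_\pm}/2$ if $k=-1$.

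If $\beta=0$, it follows that $R\to\infty$. Otherwise $R$ is eventually bounded above and away from zero, and
$$\limsup R\le(1+O(\varepsilon))\,e^{\Delta}\liminf R.$$
Since $\varepsilon$ and $\Delta$ are arbitrarily small, the limit exists. ∎

**Theorem 1.** *A cosmology without particle horizon is extendible if and only if Eq. (1) holds.*

*Proof.* Sufficiency was shown in the introduction. The case $k=1$ is [13, Theorem 1.5]. For $k=0$,
$$\int_{-\infty}^{-1}R\,\frac{d\eta}{|\eta|}=\int_{-\infty}^{-1}a\,d\eta<\infty,$$
so $\liminf R=0$, and Lemma 3 excludes an extension. For $k=-1$, Lemma 3 leaves only Eq. (1) and the case $R\to\infty$. The latter is excluded by [13, Theorem 1.6]. ∎

## 4 Cosmologies with particle horizons

Now let $\eta=\int_0^tdt/a$, and suppose that $\mathcal M$ is extendible. For $x\in\overline B$ and small $\eta$, write the point of the vertical line over $x$ at conformal time $\eta$ in two ways:
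$$(f(x)+H_\eta(x),\,x)\ \text{ in the chart},\qquad(\eta,Y_\eta(x))\ \text{ in }\mathcal M.$$
Each $Y_\eta$ is an embedding, and $\dot Y=\partial_\eta Y_\eta$ has length less than $1$. So $Y_\eta$ converges uniformly to a continuous map $Y_0$. Let $\mu$ be the image of Lebesgue measure on $B$ under $Y_0$. Define the mean velocity and its reciprocal Lorentz factor by
$$n_\eta=\eta^{-1}\exp_{Y_0}^{-1}Y_\eta,\qquad s_\eta=\sqrt{1-|n_\eta|^2}>0.$$
Let $T(\eta,y)$ be the function $x^0$ expressed in the coordinates of $\mathcal M$.

**Lemma 4.** *For small $\eta$ the following hold.*

*(a) $Y_0$ is injective, and there is an open ball $O\subset Y_0(B)$ with $O\subset Y_\eta(B)$.*

*(b) $t\,s_\eta\le(1+O(\varepsilon))H_\eta$. If $Q\subset\Sigma$ is a bounded Borel set with $\eta$-neighborhood $Q^\eta$, then*
$$\int_{Y_0^{-1}(Q)}s_\eta\,dx\le Ca^d\operatorname{vol}(Q^\eta).$$

*(c) $|n_\eta-n_{\eta/2}|\le s_\eta+C\eta$.*

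*(d) Under the change of variables $y=Y_\eta(x)$,*
$$\partial_\eta T\,d\mathrm{vol}_h=\kappa\,a^{1-d}\,dx,\qquad\nabla_hT=-(\partial_\eta T)\,X,$$
*where $\kappa=1+O(\varepsilon)$, $|X|<1$, $|X-\dot Y|=O(\varepsilon)$ and $|X-\dot Y|^2\le4(1-|\dot Y|^2)$.*

*Proof.* (a) Suppose $Y_0(x)=Y_0(x')$. Each point of the vertical line over $x'$ then lies in the future of the initial part of the line over $x$. Lemma 2 gives $|x-x'|\le2(f(x')-f(x))$, and by symmetry $x=x'$.

By invariance of domain, $Y_0(B)$ contains a closed ball $\overline O$. For small $\eta$, the set $Y_\eta(\partial B)$ misses $\overline O$, while $Y_\eta(B)$ meets $O$. So $Y_\eta(B)\cap O$ is nonempty, open and closed in $O$.

(b) Join the points at conformal times $\eta'<\eta$ on a vertical line by moving along a geodesic of $\Sigma$ at constant speed. This timelike curve lies in $U^+$ by Lemma 2, so its proper time is at most $(1+O(\varepsilon))H_\eta$. As $\eta'\to0$, that proper time tends to $t\,s_\eta$.

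The region $\{x\in Y_0^{-1}(Q),\ 0<x^0-f(x)<H_\eta(x)\}$ lies in $(0,t)\times Q^\eta$, whose volume is at most $t\,a^d\operatorname{vol}(Q^\eta)$. This gives the second inequality.

(c) For Euclidean vectors $n,n'$ and $0<\eta'<\eta$,
$$|\eta n-\eta'n'|^2=(\eta-\eta')(\eta|n|^2-\eta'|n'|^2)+\eta\eta'|n-n'|^2.$$
So the causal inequality $|\eta n-\eta'n'|\le\eta-\eta'$ is equivalent to
$$\eta\eta'|n-n'|^2\le(\eta-\eta')\left[\eta(1-|n|^2)-\eta'(1-|n'|^2)\right].\tag{2}$$
For $k=0$, take $\eta'=\eta/2$. For $k\ne0$, normal coordinates distort distances by a factor $1+O(\eta^2)$, which adds $C\eta^2$ to the bound for $|n-n'|^2$.

(d) Write $\partial_0=\zeta(\partial_\eta+\dot Y)$ and $-\operatorname{grad}x^0=\zeta'(\partial_\eta+X)$. Both vectors are future timelike, and
$$\partial_\eta T=a^2\zeta',\qquad\nabla_hT=-a^2\zeta'X.$$
For every future causal vector $w$ we have $dx^0(w)=-(1+O(\varepsilon))\,g(\partial_0,w)$. Taking $w=\partial_\eta$ gives $\zeta'=(1+O(\varepsilon))\zeta$. Taking $w=\partial_\eta+\Phi$ with $|\Phi|\le1$ then gives
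$$1-\langle X,\Phi\rangle=(1+O(\varepsilon))(1-\langle\dot Y,\Phi\rangle).$$
Hence $|X-\dot Y|=O(\varepsilon)$. The choice $\Phi=\dot Y$ gives
$$|X-\dot Y|^2\le2(1-\langle X,\dot Y\rangle)\le4(1-|\dot Y|^2).$$
Finally, contracting the spacetime volume form with $\partial_0$ and restricting to a slice gives $(1+O(\varepsilon))\,dx=\zeta a^{d+1}d\mathrm{vol}_h$. ∎

**Theorem 2.** *A cosmology with a particle horizon is inextendible if $\int_0^1a(t)^d\,dt/t<\infty$.*

*Proof.* Suppose it is extendible. Since $a\eta\ge t$, we have $d\eta/\eta\le dt/t$. So the values of $a^d$ at $\eta=2^{-j}$ are summable. By Lemma 4(b) and (c), $n_{2^{-j}}$ converges almost everywhere on $B$ to a unit vector $n(x)$.

Because $Y_0$ is a homeomorphism onto its image, we may regard $n$ as a measurable vector field on $O$. Approximate it in $L^1(\mu)$ by a smooth field $\Phi$, compactly supported in $O$, with
$$|\Phi|\le1,\qquad\int_B\langle\Phi(Y_0),n\rangle\,dx\ge\tfrac12\mu(O)>0.$$
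The function $T$ is bounded and $d\ge2$. Lemma 4(d) and integration by parts therefore give
$$\int_B\kappa\,\langle\Phi(Y_\eta),X\rangle\,dx=a^{d-1}\int_OT\operatorname{div}\Phi\;d\mathrm{vol}_h\longrightarrow0\qquad(\eta\to0).$$
For small $\eta$, the integrand on the left vanishes outside $Y_0^{-1}(O)$. Hence
$$\int_B\langle\Phi(Y_\eta),\dot Y\rangle\,dx\le O(\varepsilon)\mu(O)+o(1).$$
The average of the left side over $0<\eta<2^{-j}$ equals $\int_B\langle\Phi(Y_0),n_{2^{-j}}\rangle\,dx+o(1)$. Letting $j\to\infty$ gives $\frac12\mu(O)\le O(\varepsilon)\mu(O)$, which is false for small $\varepsilon$. ∎

## 5 The critical rate of expansion

**Theorem 3.** *Let $k=0$, and suppose $a(t)|\log t|^c\to1$ as $t\to0^+$, where $c>0$.*

*(a) If $c>1/(2d)$, then $\mathcal M$ is inextendible.*

*(b) If $c<1/(2d)$, then $\mathcal M$ is extendible.*

These cosmologies have particle horizons. With $\eta=\int_0^tdt/a$ we have $t\sim a\eta$ and $a\sim|\log\eta|^{-c}$.

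### 5.1 Inextendibility

Theorem 2 used summability of the changes in direction of $n_\eta$. Here square summability will suffice. We keep the notation of Section 4 and use $Y_0$ to regard functions of $x$ as functions on $O$.

**Lemma 5.** *Let $0<\theta<1/8$, and let $\varepsilon$ be sufficiently small. For all large $j$ and every cube $Q\subset O$ of side $2^{-j}$, there is a vector $n_Q$ such that on $Q$, for $\eta\le2^{-j}$,*
$$s_\eta+|n_\eta-n_Q|\le C(2^j\eta)^{-\theta}\left(j^{-cd}\frac{|Q|}{\mu(Q)}\right)^{\frac{1-2\theta}{1+2\theta}}.$$

*Proof of Theorem 3(a).* Suppose $\mathcal M$ is extendible. By Theorem 2 we may assume $c\le1/d$. Since $cd>1/2$, we can choose $\theta$ so that
$$\phi_j=j^{\,3\theta-cd(1-2\theta)/(1+2\theta)}$$
is square summable. Put $\lambda_j=2^{-j}j^{-3}$, and define
$$\overline T_j=\frac1{\lambda_j}\int_{\lambda_j}^{2\lambda_j}T\,d\eta,\qquad M_j=\frac1{\lambda_j}\int_{\lambda_j}^{2\lambda_j}\kappa\,a^{1-d}X\,d\eta .$$
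The first integral is taken at fixed $y$, and the second at fixed $x$. On this range $a^{1-d}\asymp j^{c(d-1)}\le j$.

A direct expansion gives
$$\frac1\eta\int_0^\eta\left(|\dot Y-n_\eta|^2+1-|\dot Y|^2\right)d\eta'=s_\eta^2 .$$
With Lemma 4(d) and the Cauchy-Schwarz inequality, this yields
$$M_j=w_j\left(n_{2\lambda_j}+O(s_{2\lambda_j})\right),\qquad w_j\asymp j^{c(d-1)}.\tag{3}$$
Lemma 4(d) also gives $\int_O|\overline T_{j+1}-\overline T_j|\,dy\le Cj\lambda_j$.

Translate the dyadic grid of $\mathbb R^d$ by a vector in $[0,1]^d$. Let $\mathcal F_j$ be the union of the faces of its cubes of side $2^{-j}$, and put
$$e_j=j\,\mu\{\operatorname{dist}(\cdot,\mathcal F_{j+1})\le2\lambda_j\}+\int_{\mathcal F_{j+1}\cap O}|\overline T_{j+1}-\overline T_j| .$$
The mean of $e_j$ over all translations is at most $Cj2^j\lambda_j=Cj^{-2}$. Fix a translation with $\sum e_j<\infty$. The faces then have $\mu$-measure zero.

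For a cube $Q'\subset O$, Lemma 4(d) gives
$$\int_{Q'}\nabla T\,dy=-\int_{Y_\eta^{-1}(Q')}\kappa\,a^{1-d}X\,dx.$$
The sets $Y_\eta^{-1}(Q')$ and $Y_0^{-1}(Q')$ differ only where $Y_0$ is within $\eta$ of $\partial Q'$. Average in $\eta$ and apply the divergence theorem to $\overline T_{j+1}-\overline T_j$. Summing over the grid cubes $Q'\subset O$ of side $2^{-j-1}$, we obtain
$$\sum_{Q'}\left|\int_{Q'}(M_{j+1}-M_j)\,d\mu\right|\le Ce_j.\tag{4}$$

Fix a small grid cube $Q_0\subset O$, and let $D=2|Q_0|/\mu(Q_0)$. Call a dyadic subcube *good* if it and all its ancestors in $Q_0$ satisfy $|Q|\le D\mu(Q)$. The maximal cubes that are not good are disjoint, so their total $\mu$-measure is at most $|Q_0|/D$. Hence the family $\mathcal G_j$ of good cubes of side $2^{-j}$ has total measure at least $\mu(Q_0)/2$.

Let $j$ be large and $Q\in\mathcal G_j$. By Lemma 5 and Eq. (3), $|M_j|\asymp j^{c(d-1)}$ on $Q$, and $M_j$ makes an angle at most $C\phi_j$ with $n_Q$. Therefore
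$$\int_Q|M_j|\,d\mu\le(1+C\phi_j^2)\left|\int_QM_j\,d\mu\right|.\tag{5}$$
Define
$$Z_j=\sum_{Q\in\mathcal G_j}\left|\int_QM_j\,d\mu\right|.$$
Eqs. (4) and (5) give $Z_{j+1}\le(1+C\phi_j^2)Z_j+Ce_j$, so $Z_j$ is bounded. But Eq. (5) also gives $Z_j\ge C^{-1}j^{c(d-1)}\mu(Q_0)\to\infty$, a contradiction. ∎

### 5.2 Construction of the extension

We build spacelike hypersurfaces whose induced metrics shrink to zero, and then interpolate between them. The notation in this subsection is independent of Sections 2–4, and norms are Euclidean.

Fix $\theta>0$ such that $\sigma=c(1+\theta)$ satisfies $d\sigma+\theta<1/2$. This is possible because $c<1/(2d)$. Put $K=2^d(d-1)$ and
$$a_j=j^{-\sigma},\quad\Gamma_j=j^{d\sigma+\theta},\quad\Lambda_j=e^{j^{1+\theta}},\quad\omega_j=e^{-j^\theta/(2K+1)},\quad\eta_j=\omega_j/\Lambda_j .$$

Let $m_\nu=-\nu(dx^0)^2+|dx|^2$. Consider a map $F_j=(T_j,\Psi_j):\mathbb R^d\to\mathbb R\times\mathbb R^d$ and a function $\nu_j:\mathbb R^d\to[1,2]$. At each $y$, let $\gamma_j$ be the pullback of $m_{\nu_j(y)}$ by $dF_j$, and let $N_j$ be the future unit normal for this metric. Put $V_j=a_jN_j$, and let $A_j=(V_j,dF_j)$ be the resulting square matrix.

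**Lemma 6.** *There are smooth $F_j$ and $\nu_j$ for $j\ge j_0$, with $\Psi_{j_0}$ an invertible linear map, such that the following hold uniformly on $\mathbb R^d$.*

*(i) $|\gamma_j-a_j^2I|\le\omega_j^{1/2}$, $\ 1+1/j\le|dT_j|\le a_j\Gamma_j$, and $|D^2F_j|,|D\nu_j|\le\Lambda_j$.*

*(ii) $|F_{j+1}-F_j|\le\omega_j^{1/2}\eta_j$ and $0\le\nu_{j+1}-\nu_j\le2(a_j^2-a_{j+1}^2)$.*

*(iii) $|V_{j+1}-V_j|=o(a_j/\Gamma_j)$ and $|(0,dF_{j+1}-dF_j)A_j^{-1}|=o(1)$.*

*Proof of Theorem 3(b).* We have
$$A_j^{\mathsf T}m_{\nu_j}A_j=\operatorname{diag}(-a_j^2,\gamma_j),\qquad(N_j^0)^2=\nu_j^{-1}+|dT_j|_{\gamma_j}^2.\tag{6}$$
With (i), this gives $|A_j|\le Ca_j\Gamma_j$ and $|A_j^{-1}|\le C\Gamma_j/a_j$. The cofactor formula for the normal gives $|dV_j|\le j^C\Lambda_j$. By (ii), $\nu_j$ converges uniformly to a continuous function $\nu$.

Let $\chi$ be a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $G_j(\eta,y)=F_j(y)+\eta V_{j-1}(y)$. For large $j$, define
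$$G=G_j+\chi(\eta/\eta_j)\,(G_{j+1}-G_j)\qquad\text{on }2\eta_{j+1}\le\eta\le2\eta_j .$$
These pieces join smoothly. On the $j$th piece, $a(\eta)/a_j\to1$ uniformly, and
$$\partial_\eta G=V_j+O(|V_j-V_{j-1}|)+O(\omega_j^{1/2}),$$
$$\partial_yG=dF_j+\chi\,(dF_{j+1}-dF_j)+O(j^C\omega_j).$$
By (iii), $DG\,A_j^{-1}\to I$. Eq. (6) and (i) then show that the metric $\hat g$ obtained by pushing $g$ forward with $DG$ satisfies
$$\hat g=m_{\nu(y)}+o(1)\qquad\text{uniformly as }\eta\to0.\tag{7}$$

Restrict $G$ to $0<\eta<\eta_*$, with $\eta_*$ small. By Eq. (7), $\partial_0$ is timelike for $\hat g$, while the slices $G(\eta,\cdot)$ are spacelike. So the spatial part of $G(\eta,\cdot)$ is a local diffeomorphism of $\mathbb R^d$. It stays a bounded distance from $\Psi_{j_0}$, so it is proper and hence a diffeomorphism. Call its inverse $Y_\eta$.

Each slice is thus a graph $x^0=f_\eta(x)$, with $|\nabla f_\eta|\le2$. Since $\partial_\eta G$ is future timelike, $\partial_\eta f_\eta>0$. The functions $f_\eta$ are locally bounded below by (ii), so they decrease to a Lipschitz function $f_0$ as $\eta\to0$. It follows that $G$ is a diffeomorphism onto $\{f_0<x^0<f_{\eta_*}\}$.

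Vertical lines are timelike, so $|\partial_\eta Y_\eta|<1$, and $Y_\eta$ converges uniformly to a continuous map $Y_0$. Define
$$\hat g=-\nu(Y_0(x))\,(dx^0)^2+|dx|^2\qquad\text{for }x^0\le f_0(x).$$
By Eq. (7), $\hat g$ is a continuous Lorentzian metric on $\{x^0<f_{\eta_*}\}$. Glue this set to $\mathcal M$ by $G$. The result is Hausdorff, because $G$ leaves every compact subset of this set as $\eta\to\eta_*$. It is the required extension. ∎

## 6 Examples

Klein and Reschke [6] call an increasing scale factor with $a(0)=0$ *regular* if $a\ddot a/\dot a^2\le1$. They call it *strongly regular* if this quotient is also bounded below by a constant $-K_0$. Their scale factors are $C^2$, which is all that our inextendibility proofs use.

**Corollary 1.** *If $a(t)$ is strongly regular, then $\mathcal M$ can be extendible only if Eq. (1) holds. In particular, no flat cosmology with a strongly regular scale factor is extendible. There are, however, extendible flat cosmologies with regular scale factors.*

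*Proof.* We have $0\le(a/\dot a)'\le1+K_0$. The limit of $a/\dot a$ at $t=0$ is zero, because $\int_0^1\dot a/a=\infty$. So $\dot a/a\ge1/((1+K_0)t)$, and $a(t)\le a(1)\,t^{1/(1+K_0)}$ for $t\le1$. Now apply Theorems 1 and 2.

For the last assertion, take $a=|\log t|^{-c}$ near $t=0$, with $c<1/(2d)$. Its Hubble parameter $c/(t|\log t|)$ is decreasing there, so it can be continued to a regular scale factor. Apply Theorem 3(b). ∎

Among the power laws $a=t^\alpha$ with $\alpha>0$, and for all three values of $k$, only the Milne universe is extendible. In particular, the radiation and dust universes $a=t^{1/2}$ and $a=t^{2/3}$ are inextendible. So are the flat fluid models with positive cosmological constant considered in [6], since they behave like power laws near $t=0$.

For $k=-1$, let $a=e^\eta(2+\sin\log|\eta|)$ for very negative $\eta$. Here $R$ is bounded but has no limit, a case left open in [13]. Theorem 1 shows that there is no extension.

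## 7 Conclusions

For every expanding cosmology without particle horizon, and for every one with $\int_0^1a^d\,dt/t<\infty$, the Milne-like condition (1) is necessary and sufficient for a continuous extension. For flat models, the transition from inextendibility to extendibility occurs at $a\sim|\log t|^{-1/(2d)}$. In four spacetime dimensions the critical exponent is $1/6$.

We have not decided the endpoint $c=1/(2d)$. The sharp exponent is proved only for the flat family of Theorem 3. For curved models and for irregular scale factors with particle horizons, our result is Theorem 2.

## 8 Appendix

### Proof of Lemma 5

Write $v_\eta=\eta s_\eta^2$. By Eq. (2), $v_\eta$ is nondecreasing, and
$$|n_\eta-n_{\eta'}|^2\le v_\eta/\eta'\qquad(\eta'<\eta).\tag{8}$$
Also, $v_\eta/2\le\eta-|Y_\eta-Y_0|\le v_\eta$.

*Slow variation.* Let $s_1=s_{\eta/2}$. Let $s_2$ be the corresponding quantity for the mean velocity on $(\eta/2,\eta)$. Apply Jensen's inequality to the proper time of the vertical line on each half of $(0,\eta)$. With Lemma 4(b) and $t\sim a\eta$, this gives, for small $\eta$,
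$$(1-O(\varepsilon))\,a\eta s_\eta\le H_\eta\le(1+O(\varepsilon))\,a\eta\,\frac{s_1+s_2}2 .$$
Convexity of $|\cdot|^2$ gives $(s_1^2+s_2^2)/2\le s_\eta^2$. Together these imply $s_1/s_\eta=1+O(\sqrt\varepsilon)$. For $\varepsilon$ small in terms of $\theta$, iteration and the monotonicity of $v_\eta$ give
$$H_\eta\asymp a\sqrt{\eta v_\eta},\qquad C^{-1}(\eta'/\eta)^\theta\le s_{\eta'}/s_\eta\le C(\eta/\eta')^\theta\quad(\eta'\le\eta).\tag{9}$$

*Comparison of two vertical lines.* Put $v_*=4\sqrt d\,2^{-j}$. For each $x\in Y_0^{-1}(Q)$, choose a conformal time $\eta(x)$ at which $v_\eta(x)=v_*$. These times exist for large $j$ and tend to zero uniformly. Let $z(x)$ be the corresponding point, and let $H(x)$, $n(x)$ and $s(x)$ be the corresponding values. We claim that for $x,x'\in Y_0^{-1}(Q)$,
$$\eta(x)\asymp\eta(x'),\qquad|n(x)-n(x')|\le Cs(x).\tag{10}$$

Since $|Y_0(x)-Y_0(x')|\le v_*/4$, the point $z(x')$ lies in the future of the initial part of the line over $x$. Lemma 2 gives $|x-x'|\le2(f(x')+H(x')-f(x))$. Adding the symmetric inequality, we find $|x-x'|\le H(x)+H(x')$.

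By symmetry we may assume $H(x')\le H=H(x)$. Then $|x-x'|\le2H$ and $|f(x)-f(x')|\le4H$. Put
$$z_1=(f(x)+6H,\,x'),\qquad z_2=(f(x)+11H,\,x).$$
Both $z(x)$ and $z(x')$ lie in the past of $z_1$, which lies in the past of $z_2$.

By the first part of Eq. (9), $\eta(z_2)\le C\eta(x)$ and $v(z_2)\le Cv_*$. In particular, $\eta(x')\le C\eta(x)$. The function $\eta-|y-Y_0(x)|$ increases along causal curves, so also $v(z_1)\le Cv_*$. The second part of Eq. (9), applied on the line over $x'$, gives
$$v(z_1)\ge C^{-1}v_*\left(\eta(z_1)/\eta(x')\right)^{1-2\theta}.$$
Hence $\eta(x)\le\eta(z_1)\le C\eta(x')$.

Next let $\tilde n=(y(z(x'))-Y_0(x))/\eta(x')$. Then $|\tilde n|\le1$ and $|\tilde n-n(x')|\le s(x')^2$. Apply Eq. (2), with origin $Y_0(x)$, to the pair $z(x'),z_2$ and to the pair $z(x),z_2$. It shows that $\tilde n$ and $n(x)$ both lie within $Cs(x)$ of the mean velocity at $z_2$. Since $s(x)^2=v_*/\eta(x)$, this proves Eq. (10).

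*Conclusion.* Let $n_Q$ and $s_Q$ be the values of $n(x)$ and $s(x)$ at one point of $Y_0^{-1}(Q)$. By Eq. (10), throughout that set,
$$s(x)\asymp s_Q,\qquad\eta(x)\asymp2^{-j}s_Q^{-2},\qquad|n(x)-n_Q|\le Cs_Q.$$
Let $\eta\le2^{-j}$, so that $\eta\le\eta(x)$. Sum Eq. (8) over the dyadic intervals between $\eta$ and $\eta(x)$, using Eq. (9). This gives
$$s_\eta+|n_\eta-n_Q|\le Cs_Q(\eta(x)/\eta)^\theta\le C(2^j\eta)^{-\theta}s_Q^{1-2\theta}.$$
Eq. (9) also gives $s_{2^{-j}}\ge C^{-1}s_Q^{1+2\theta}$ on $Q$. Lemma 4(b) then yields $s_Q^{1+2\theta}\mu(Q)\le Cj^{-cd}|Q|$, and the lemma follows. ∎

### Proof of Lemma 6

Start with $\nu_{j_0}=1$ and
$$F_{j_0}(y)=\left(2y^1,\ \sqrt{4+a_{j_0}^2}\,y^1,\ a_{j_0}y^2,\dots,a_{j_0}y^d\right).$$
Suppose (i) holds at stage $j$. We drop the index from $a,\Gamma,\Lambda,\omega$, and put
$$p=|dT_j|,\qquad\delta=1-a_{j+1}^2/a_j^2=(2\sigma+o(1))/j.$$
The choice of $\theta$ ensures that $\sqrt\delta\,\Gamma\to0$. All constants below depend only on $d,c,\theta$, and $j_0$ is taken large in terms of them. We call a quantity *negligible* if it is $O(j^C\omega^{1/2})$.

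*Step 1: a profile.* Write $\langle\cdot\rangle$ for the mean over $\vartheta\in\mathbb R/\mathbb Z$. There is a smooth function $\Pi(\beta,\varphi,\vartheta)$, defined for $|\beta|\le d$ and $0\le\varphi\le1$, with
$$\langle\Pi\rangle=0,\qquad\langle\Pi^2\rangle=1,\qquad(\beta+\varphi\Pi)^2\le\beta^2+\varphi^2+\theta/K.\tag{11}$$

To construct it, put $\kappa=\theta/(2K)$ and $r=\beta\varphi/(\varphi^2+\kappa)$. Take the step function whose values are the two roots of $\Pi^2+2r\Pi=1$, on two arcs chosen to make its mean zero. Its mean square is $1$, and
$$(\beta+\varphi\Pi)^2-\beta^2-\varphi^2=\kappa(1-\Pi^2)\le\kappa.$$
Mollification in $\vartheta$ preserves this convex constraint and gives a function smooth in all three variables. Rescaling by a factor close to $1$ restores the mean square.

*Step 2: one corrugation.* Let $J:\mathbb R^d\to\mathbb R^{1+d}$ be a linear map that is spacelike for $m_\nu$, with induced metric $\gamma$ and future unit normal $N$. For a Euclidean unit covector $\xi$ and a number $\alpha\ge0$, put
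$$E=J\gamma^{-1}\xi/|\xi|_\gamma,\qquad u=\alpha|\xi|_\gamma.$$
For small $u$, the implicit function theorem gives a smooth solution $\hat u=u+O(u^2)$ of
$$\hat u\left\langle\frac{\Pi^2}{1+\hat u\Pi}\right\rangle^{1/2}=\frac u{\sqrt{1-u^2}}.$$
The functions $q_+=1+\hat u\Pi$ and $q_-=(1-u^2)/q_+$ then both have mean $1$. Therefore
$$w=\frac{(q_+-1)(E+N)+(q_--1)(E-N)}{2|\xi|_\gamma}$$
has mean zero, and it vanishes when $\alpha=0$.

The map $J+w\otimes\xi$ agrees with $J$ on $\ker\xi$. It replaces $E$ by $\frac12[q_+(E+N)+q_-(E-N)]$, which has squared length $1-u^2$. Its induced metric and normal are therefore
$$\gamma-\alpha^2\,\xi\otimes\xi,\qquad\cosh\psi\,N+\sinh\psi\,E,\qquad\text{where }e^{2\psi}=q_+/q_-.\tag{12}$$

*Step 3: decomposition of the defect.* Choose a smooth $\varphi$, compactly supported in $(-1,1)^d$, with $0\le\varphi\le1$, such that the functions $\varphi_i(y)=\varphi(y/\eta_j-i)$, $i\in\mathbb Z^d$, satisfy $\sum\varphi_i^2=1$. Indices that are congruent modulo $2$ give disjoint supports. On each support, $dF_j$ and $\nu_j$ vary by $O(\omega)$.

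The defect $D=\gamma_j-a_{j+1}^2I$ equals $\delta a^2I$ up to a negligible error. At the point $y_i=\eta_ji$, put $\tau_i=1/D^{-1}(dT_j,dT_j)$. There $D-\tau_i\,dT_j\otimes dT_j$ is positive semidefinite, with kernel spanned by $D^{-1}dT_j$. Diagonalizing it gives
$$D=\tau_i\,dT_j\otimes dT_j+\sum_{l=1}^{d-1}\alpha_{il}^2\,\xi_{il}\otimes\xi_{il}\qquad\text{at }y_i.$$
Here the $\xi_{il}$ are unit covectors, $\alpha_{il}=(1+o(1))a\sqrt\delta$, and $\tau_i=(1+o(1))\delta a^2/p^2$. The inner product $\xi_{il}\cdot dT_j$ is negligible on the support of $\varphi_i$.

The term in the direction $dT_j$ is absorbed into the ambient metric by setting
$$\nu_{j+1}=\nu_j+\sum_i\tau_i\varphi_i^2.$$
This satisfies (ii), and $|D\nu_{j+1}|\le\Lambda/\omega$. Summing (ii) gives $\nu_{j+1}\le1+2a_{j_0}^2\le2$. With respect to $m_{\nu_{j+1}}$, the map $F_j$ induces the metric
$$a_{j+1}^2I+\sum_{i,l}\varphi_i^2\alpha_{il}^2\,\xi_{il}\otimes\xi_{il}+O(j^C\omega).\tag{13}$$
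The normal has changed by $O(\delta\Gamma)$. Indeed, the conormal is unchanged, $|N_j|\le Cp/a$, and $\nu$ has changed by $O(\delta a^2/p^2)$.

*Step 4: removal of the remaining terms.* We perform $K$ corrugations, one for each $l$ and each class of indices modulo $2$. Before the $r$th corrugation, the current map $F=(T,\Psi)$ will satisfy
$$\gamma=a^2(I+O(\delta)),\qquad|dT-dT_j|^2\le d\,\delta p^2,\qquad|D^2F|\le L=\Lambda\omega^{1-2r}.\tag{14}$$
This holds for $r=1$.

Mollify $dF$ and $\nu_{j+1}$ at scale $\lambda=\omega/L$, obtaining $J$ and $\tilde\nu$. They differ from the originals by $O(\omega)$. Their first derivatives are $O(L)$ and their second derivatives are $O(L^2/\omega)$. For each $i$ in the chosen class, apply Step 2 to $(J,\tilde\nu)$ near the support of $\varphi_i$, with
$$\xi=\xi_{il},\qquad\alpha=\varphi_i\alpha_{il},\qquad\varphi=\varphi_i,\qquad\beta=\frac{\xi\cdot J^0}{\sqrt\delta\,p(y_i)}.$$
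Here $J^0$ is the time row of $J$. Eq. (14) gives $|\beta|\le d$ and $u=O(\sqrt\delta)$. Call the resulting function $w_i(y,\vartheta)$, and replace $F$ by
$$F'=F+\lambda\sum_i\int_0^{\xi_{il}\cdot y/\lambda}w_i(y,\vartheta)\,d\vartheta .$$
Each integral is periodic in its upper limit.

The function $w_i$ is built from $(J,\tilde\nu,\varphi_i)$ using fixed smooth functions, rational operations and square roots. All denominators and radicands exceed $j^{-C}$. The chain rule therefore gives
$$|F'-F|\le j^C\lambda,\qquad dF'=dF+\sum_iw_i\otimes\xi_{il}+O(j^C\omega),\qquad|D^2F'|\le L/\omega^2 .$$
By Eq. (12), the corresponding terms of Eq. (13) have been removed, with an error $O(j^C\omega)$.

It remains to control $dT$. Eq. (14) shows that the time component of $E$ is $O(\sqrt\delta\,p/a)$, which is bounded. Since $E$ is a unit spacelike vector, $|E|\le C$. Also $N^0=(1+o(1))p/a$, by Eq. (6). Consequently
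$$|w_i|\le C\sqrt\delta\,p,\qquad w_i^0=\sqrt\delta\,p\,(\varphi_i\Pi+o(1)).\tag{15}$$
By Eq. (11), the corrugation increases $|dT|^2$ by at most
$$\delta p^2\left(2\beta\varphi_i\Pi+\varphi_i^2\Pi^2+o(1)\right)\le\delta p^2\left(\varphi_i^2+\theta/K+o(1)\right).$$
Every direction $\xi_{il}$ in use at a given point is orthogonal to $dT_j$ up to a negligible error. So, after any number of these corrugations and up to negligible errors,
$$p^2+|dT-dT_j|^2=|dT|^2\le p^2\left(1+\delta(d-1+\theta+o(1))\right).\tag{16}$$
This verifies Eq. (14) for the next corrugation.

*Step 5: verification.* Let $F_{j+1}$ be the map obtained after $K$ corrugations. Its metric error is $O(j^C\omega)$, which is at most $\omega_{j+1}^{1/2}$. Its second derivatives are bounded by $\Lambda\omega^{-2K-1}\le\Lambda_{j+1}$.

The lower bound for $|dT_{j+1}|$ follows from Eq. (16), because $1/j-1/(j+1)$ dominates any negligible quantity. The upper bound follows from Eq. (16) as well, because $\sigma<1$ and
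$$\left(\frac{a_{j+1}\Gamma_{j+1}}{a_j\Gamma_j}\right)^2=1+\frac{2\sigma(d-1)+2\theta+o(1)}j.$$
This proves (i). The total displacement is $O(j^C\omega\eta_j)$, which completes the proof of (ii).

By Eq. (12) and $|E|\le C$, each corrugation changes the normal by $O(\delta\Gamma+\sqrt\delta)=O(\sqrt\delta)$. Together with Step 3, this gives
$$|V_{j+1}-V_j|\le Ca\sqrt\delta=o(a/\Gamma).$$

Finally, by Eq. (6), the covector $(0,\xi_{il})A_j^{-1}$ is the $m_{\nu_j}$-dual of $dF_j\gamma_j^{-1}\xi_{il}$. On the support of $\varphi_i$, this vector has negligible time component and length $O(1/a)$. With Eq. (15), we conclude that
$$|(0,dF_{j+1}-dF_j)A_j^{-1}|\le C\sqrt\delta\,\Gamma\to0.$$
This proves (iii). ∎
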